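\documentclass{amsart}

\usepackage{amssymb}
\numberwithin{equation}{subsection}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\dpt}{dp}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\oo}{\mathfrak o}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\tT}{\tilde T}

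\title[Alcove walks, biclosed sets and positivity]{Alcove walks, biclosed sets\\ and positivity in Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the Rouquier complex of an unfolded alcove walk is perverse, for
every Coxeter group of finite rank and every biclosed orientation of its walls.
This yields a positivity statement conjectured by Dyer. The proof rests on two
further conjectures of Dyer, which we also prove: every chain of biclosed sets
comes from a reflection order, and the biclosed sets form a complete lattice.
\end{abstract}

\section{Introduction}

\subsection{}
G\"ortz \cite[Theorem 3.1.1]{G} showed that in an affine Hecke algebra the
product of the generators $T_s^{\pm1}$ along an unfolded alcove walk depends
only on the end point. The signs are prescribed by an orientation which, on
any finite set of walls, points away from some alcove (or towards one).

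We extend this theorem to all biclosed orientations of an arbitrary Coxeter
system $(W,S)$ of finite rank, and strengthen its conclusion: the product is
the class of a perverse complex, and it has positive coefficients in two bases.
A set $A$ of positive roots is \emph{closed} if it contains every root which is
a positive linear combination of two of its elements. It is \emph{biclosed} if
$A$ and $\Phi^+\setminus A$ are closed. Below, $B_z$ is the indecomposable
Soergel bimodule of $z\in W$, $F_s$ is the Rouquier complex of $s\in S$, and
$C_z$ is the Kazhdan--Lusztig basis element; see sections \ref{notation} and
\ref{perversity}.

\begin{theorem}\label{main}
Let $A\subseteq\Phi^+$ be biclosed, and let $w=s_1\cdots s_n$ be any
expression, reduced or not. Put $\beta_\nu=s_1\cdots s_{\nu-1}\alpha_{s_\nu}$ and
\[
\varepsilon_\nu=\begin{cases}
1&\text{if }\beta_\nu\in\Phi^+\setminus A\text{ or }-\beta_\nu\in A,\\
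-1&\text{otherwise.}\end{cases}
\]
The element $\Psi_A(w)=\tT_{s_1}^{\varepsilon_1}\cdots\tT_{s_n}^{\varepsilon_n}$
and the homotopy type of
$F_A(w)=F_{s_1}^{\varepsilon_1}\otimes\cdots\otimes F_{s_n}^{\varepsilon_n}$
depend only on $w$ and $A$, and they have the following properties.
\begin{enumerate}
\item $F_A(w)$ is perverse: it is homotopy equivalent to a complex whose term
in degree $i$ has the form $\bigoplus_z B_z(i)^{\oplus m_{z,i}}$.
\item $\Psi_A(w)=\sum_{z,i}m_{z,i}\,q^{i/2}C_z$. In particular
$\Psi_A(w)\in\sum_z\mathbb Z_{\ge0}[q^{\pm1/2}]\,C_z$.
\item $\Psi_A(w)\in\sum_z\mathbb Z_{\ge0}[\xi]\,\tT_z$, where
$\xi=q^{-1/2}-q^{1/2}$.
\end{enumerate}
Conversely, if $A\subseteq\Phi^+$ is any subset such that (3) holds for the
products along all minimal galleries, with arbitrary starting chamber, then $A$
is biclosed.
\end{theorem}

This is proved in section \ref{positivity}. The independence of the expression
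is already known in this generality, by work of Dyer \cite[\S9]{Dnil} and
Schmidt \cite{S}. The positivity in (2) was conjectured by Dyer; see the
introduction of Gobet's paper \cite{Go}, whose conventions differ from ours by
$w\mapsto w^{-1}$. For $A=\emptyset$, parts (1) and (2) are due to Elias and
Williamson \cite{EW}. Gobet proved them when $A$ or its complement is finite.
This covers the orientations of \cite{G}, but not all biclosed orientations of
an affine Weyl group (Example \ref{ex}). For initial sections of reflection
orders, (3) goes back to Dyer's path formulas \cite{Dsh}.

\subsection{}
A \emph{reflection order} is a total order on $\Phi^+$ in which a positive
combination of two positive roots always lies between them. Its initial
sections are biclosed, and for them Theorem \ref{main} follows by reversing one
wall at a time. The difficulty is that an arbitrary biclosed set comes with no
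such order. Most of the paper is devoted to the following result.

\begin{theorem}\label{dyer}
Let $(W,S)$ be a Coxeter system of finite rank.
\begin{enumerate}
\item Every chain of biclosed sets consists of initial sections of one
reflection order.
\item The smallest closed set containing a union of biclosed sets is biclosed.
Hence the biclosed sets form a complete lattice.
\end{enumerate}
\end{theorem}

These statements were conjectured by Dyer \cite[\S2]{Dweak}; the first is known
as Conjecture A. Beyond finite groups, Conjecture A and the lattice property
were known in affine type \cite{BS} and in rank three \cite{B+}.

We prove Theorem \ref{dyer} in section \ref{biclosed} by realizing every
biclosed set by a torsion class of modules over a preprojective algebra. Such a
relationship was proposed by Dana, Speyer and Thomas \cite{DST}. It was
established by Mizuno \cite{M} in Dynkin type and by Barkley \cite{Ba} in type
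$\tilde A$. We use the reflection functors of Baumann and Kamnitzer \cite{BK},
and our proof of their braid relations is modelled on \cite{BIRS}. The use of
fusion categories for non-crystallographic groups is taken from Heng \cite{H}
and Heng and Licata \cite{HL}. The labelling of cover relations by bricks comes
from \cite{BCZ,DIRRT}. The new step is Proposition \ref{forced}, which shows
that a join of torsion classes acquires new roots only through rank two
subsystems.

\section{Orientations}

\subsection{Notation}\label{notation}
Let $V$ be the real vector space with basis $(\alpha_s)_{s\in S}$ and bilinear
form $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st})$. The group $W$ acts by
$s\gamma=\gamma-(\gamma,\alpha_s)\alpha_s$, with root system
$\Phi=\Phi^+\sqcup-\Phi^+$. We write $s_\beta$ for the reflection in a root
$\beta$. For a word $s_1\cdots s_n$ we always put
$\beta_\nu=s_1\cdots s_{\nu-1}\alpha_{s_\nu}$. These roots are positive if the
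word is reduced.

The \emph{depth} $\dpt\beta$ of $\beta\in\Phi^+$ is the minimal length of an
element making $\beta$ negative. If $\beta\ne\alpha_s$, then $\dpt s\beta$ and
$\dpt\beta$ differ by at most one. If $\beta$ is not simple, there is an $s$
with $(\beta,\alpha_s)>0$, and then $\dpt s\beta=\dpt\beta-1$; see
\cite[\S4.6]{BB}.

If $P$ is a plane spanned by two roots, then $\Phi\cap P$ is the root system of
a maximal dihedral reflection subgroup \cite[Remark 3.2]{Dbr}, of order
$2m\le\infty$, say. We enumerate it as $\{\pm\rho_i;\ i\in\mathbb Z\}$, with
simple roots $\rho_1$ and $-\rho_0$, in such a way that
\begin{equation}\label{rho}
s_{\rho_i}\rho_j=-\rho_{2i-j}.
\end{equation}
If $m<\infty$, then $\rho_{i+m}=-\rho_i$, and the positive roots in angular
order are $\rho_1,\dots,\rho_m$. If $m=\infty$, they are
$\rho_1,\rho_2,\dots,-\rho_{-1},-\rho_0$.

The Hecke algebra over $\mathbb Z[q^{\pm1/2}]$ has the standard basis
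$\tT_w=q^{-\ell(w)/2}T_w$, and $\tT_s^{-1}=\tT_s+\xi$. Its two Kazhdan--Lusztig
bases \cite{KL} are normalized by $C'_s=\tT_s+q^{-1/2}$ and
$C_s=\tT_s-q^{1/2}$.

\subsection{Closed orientations}
\begin{defn}
An \emph{orientation} is a subset $\oo\subset\Phi$ with
$\Phi=\oo\sqcup-\oo$. The step from the chamber $x\in W$ to $xs$ has sign $1$
if $x\alpha_s\in\oo$, and sign $-1$ otherwise.
\end{defn}

The orientations are the sets $\oo_A=(\Phi^+\setminus A)\cup-A$ for
$A\subseteq\Phi^+$, and $\oo_A$ gives the signs of Theorem \ref{main}. We let
$W$ act on subsets of $\Phi^+$ by $\oo_{w\cdot A}=w\oo_A$. Thus
$\alpha_s\in s\cdot A$ if and only if $\alpha_s\notin A$, while any other
positive root $\gamma$ lies in $s\cdot A$ if and only if $s\gamma\in A$.

The set $A$ is biclosed if and only if $\oo_A$ is closed in $\Phi$. Indeed, both
conditions say that no three elements of $\oo_A$ satisfy a linear relation with
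positive coefficients. In particular $W$ permutes the biclosed sets.

\begin{example}\label{ex}
The orientation $x\Phi^+$ points away from the chamber $x$, and it is closed.
Closedness involves only three roots at a time, so all orientations considered
in \cite{G} are closed.

In type $\tilde A_3$, let $A$ consist of the positive affine roots whose finite
part is $\pm(e_1-e_2)$ or $e_i-e_j$ with $i\le2<j$. This set is biclosed. The
relation
\[(e_1-e_2)+(e_2-e_1+\delta)=(e_3-e_4)+(e_4-e_3+\delta)\]
shows that on these four walls $\oo_A$ agrees with no orientation $\pm x\Phi^+$.
\end{example}

\subsection{Independence of the expression}
We recall the following known fact. The proof is that of \cite{G}.

\begin{lemma}\label{indep}
For a closed orientation, the signed product of generators along a gallery, as
an element of the Artin group, depends only on the two ends of the gallery.
\end{lemma}

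\begin{proof}
A step followed by its reverse contributes $1$. By the Coxeter presentation it
remains to treat the loop around a coset $xW_J$, where $W_J$ is finite of rank
two. The closed set $x^{-1}\oo\cap\Phi_J$ is a positive system $y\Phi_J^+$.
Starting at $xy$, both reduced words for the longest element of $W_J$ have all
signs equal to $1$. They give the same braid, so the loop contributes $1$.
\end{proof}

\section{Torsion classes}

\subsection{Definition of the module category}
For each integer $m\ge3$, the Verlinde category of $\mathfrak{sl}_2$ at level
$m-2$ is a fusion category over $\mathbb C$ containing a self-dual object of
Frobenius--Perron dimension $2\cos(\pi/m)$; see \cite{EGNO} or
\cite[\S4]{HL}. Taking a finite Deligne product, we get a fusion category $\cC$
and self-dual objects $X_{st}=X_{ts}$, for $s\ne t$, of dimension
$2\cos(\pi/m_{st})$. Here $X_{st}=0$ if $m_{st}=2$, and
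$X_{st}=\mathbf1\oplus\mathbf1$ if $m_{st}=\infty$. We use only that $\cC$ is
semisimple and rigid with finitely many simple objects, and that its dimension
function $d$ is additive, multiplicative and positive on non-zero objects.

Fix evaluation and coevaluation maps for each $X=X_{st}$. They give a bijection
\[\Hom(X\otimes Y,Z)\to\Hom(Y,X\otimes Z),\qquad
f\mapsto f^\flat=(1\otimes f)(\mathrm{coev}\otimes1).\]

A \emph{module} $M$ consists of objects $M_s$ for $s\in S$, which are possibly
infinite direct sums of objects of $\cC$, and maps
$a_{st}\colon X_{st}\otimes M_t\to M_s$ for $s\ne t$, subject to the following
relation. Put $\tilde M_s=\bigoplus_{t\ne s}X_{st}\otimes M_t$ and
\[\inn_s=(a_{st})_t\colon\tilde M_s\to M_s,\qquad
\out_s=(a_{ts}^\flat)_t\colon M_s\to\tilde M_s.\]
We require $\inn_s\out_s=0$ for all $s$.

Decomposing each $M_s$ into isotypic components identifies modules with the
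representations of a finite quiver with relations. So they form an abelian
category with enough projectives. Each $Y\in\cC$ gives an exact functor
$M\mapsto M\otimes Y$. Let $E_s$ be the module with $\mathbf1$ at $s$ and $0$
elsewhere, and let $\cS_s=\{E_s\otimes Y;\ Y\in\cC\}$. Let $\cM$ be the category
of modules having a finite filtration with subquotients in $\bigcup_s\cS_s$. For
$M\in\cM$ put $\dim M=\sum_s d(M_s)\alpha_s$.

We regard $\soc_sM=\ker\out_s$ and $\tp_sM=\coker\inn_s$ as the largest
submodule and the largest quotient of $M$ supported at $s$.

The data of $M$ involving $s$ enter the relation at a vertex $t\ne s$ only
through the term
\[a_{ts}a_{st}^\flat=(\mathrm{ev}\otimes1)(1\otimes a_{ts}^\flat a_{st})
(\mathrm{coev}\otimes1),\]
which depends only on $\phi_s=\out_s\inn_s$. We may therefore change $M$ at $s$
by factoring $\phi_s$ differently, as long as the relation at $s$ holds. Define
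$\Sigma_s^+M$ and $\Sigma_s^-M$ by the factorizations
\[\tilde M_s\longrightarrow\ker\inn_s\hookrightarrow\tilde M_s
\qquad\text{and}\qquad
\tilde M_s\twoheadrightarrow\coker\out_s\longrightarrow\tilde M_s,\]
respectively. These functors preserve $\cM$, commute with $-\otimes Y$, and kill
$\cS_s$.

\begin{lemma}\label{sigma}
\begin{enumerate}
\item $\Sigma_s^-$ is left adjoint to $\Sigma_s^+$.
\item There are natural maps $\Sigma_s^-M\to M\to\Sigma_s^+M$ which are the
identity away from $s$. The first has cokernel $\tp_sM$ and kernel
$\ker\inn_s/\operatorname{im}\out_s$.
\item $\Sigma_s^+\Sigma_s^-M=M/\soc_sM$ and
$\Sigma_s^-\Sigma_s^+M=\ker(M\to\tp_sM)$. The functor $\Sigma_s^+$ is an
equivalence from the modules with $\tp_s=0$ to those with $\soc_s=0$, with
inverse $\Sigma_s^-$. It preserves short exact sequences of modules with
$\tp_s=0$.
\item For $M\in\cM$ we have $\dim\Sigma_s^+M=s\dim M+\dim\tp_sM$ and
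$\dim\Sigma_s^-M=s\dim M+\dim\soc_sM$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both $\Hom(\Sigma_s^-M,L)$ and $\Hom(M,\Sigma_s^+L)$ consist of the families
$(f_t)_{t\ne s}$ which commute with the maps not involving $s$, and for which
the induced map $\tilde f\colon\tilde M_s\to\tilde L_s$ satisfies
$\tilde f\phi_s=\phi_s\tilde f$ and $\inn_s\tilde f\out_s=0$. This is (1). The
maps in (2) are induced by $\inn_s$ and $\out_s$. The formulas in (3) are
immediate from the definitions, and exactness follows from the snake lemma. For
(4), note that the coefficient of $\alpha_s$ in $s\dim M$ is
$d(\tilde M_s)-d(M_s)$.
\end{proof}

\begin{defn}
A \emph{real brick} is a module $N\in\cM$ with $\dim N\in\Phi^+$ and
$\End N=\mathbb C$, such that $\Hom(N\otimes Y,N)=0$ for all simple
$Y\not\cong\mathbf1$.
\end{defn}

The $E_s$ are real bricks, and the equivalences of Lemma \ref{sigma}(3) take
real bricks to real bricks.

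\begin{lemma}\label{brick}
If $N\notin\cS_s$ is a real brick, then $\tp_sN=0$ or $\soc_sN=0$.
\end{lemma}

\begin{proof}
Otherwise $N$ has a quotient $E_s\otimes Y_1$ and a submodule $E_s\otimes Y_2$
with $Y_1,Y_2$ simple. By rigidity, $Y_2$ is a summand of $Y_1\otimes Y$ for
some simple $Y$. We get a non-zero map $N\otimes Y\to N$ with image in $\cS_s$.
It must be an isomorphism, so $N\in\cS_s$.
\end{proof}

\subsection{Reflections of torsion classes}
By a \emph{torsion class} we mean a non-empty class $\cT\subseteq\cM$ which is
stable under quotients, extensions and all functors $-\otimes Y$. Put
$\cT^\perp=\{L\in\cM;\ \Hom(\cT,L)=0\}$. Torsion classes form a complete
lattice. The join $\bigvee\cT_i$ consists of the modules with a finite
filtration whose subquotients lie in $\bigcup\cT_i$.

If $\cT$ contains some $E_s\otimes Y\ne0$, then it contains the quotient $E_s$
of $E_s\otimes Y\otimes Y^*$. So there are two possibilities. Either
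$E_s\in\cT$ and $\cS_s\subseteq\cT$, or $E_s\notin\cT$ and $\tp_sM=0$ for all
$M\in\cT$. We set
\begin{equation}\label{action}
s\cT=\begin{cases}
\{M;\ \Sigma_s^-M\in\cT\}&\text{if }E_s\notin\cT,\\
\{M;\ \tp_sM=0,\ \Sigma_s^+M\in\cT\}&\text{if }E_s\in\cT.
\end{cases}
\end{equation}
The first class is a torsion class because $\Sigma_s^-$ is right exact. The
second is stable under extensions by Lemma \ref{sigma}(3). It is stable under
quotients because $\Sigma_s^+$ takes a surjection to a map with cokernel in
$\cS_s\subseteq\cT$.

Lemma \ref{sigma}(3) gives $s(s\cT)=\cT$. Thus $s$ is an order isomorphism
between the torsion classes which contain $E_s$ and those which do not. If
$E_s\notin\cT$, then $\Sigma_s^-(s\cT)=\cT$, and Lemma \ref{sigma} gives
\begin{equation}\label{transport}
\begin{aligned}
M\in\cT&\iff\Sigma_s^+M\in s\cT&&\text{whenever }\tp_sM=0,\\
M\in\cT^\perp&\iff\Sigma_s^+M\in(s\cT)^\perp&&\text{for all }M\in\cM.
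\end{aligned}
\end{equation}

\begin{lemma}\label{joinS}
If $E_s\notin\cU$, then $\Sigma_s^-$ maps $\cU\vee\cS_s$ into itself.
\end{lemma}

\begin{proof}
The modules $M$ with $\Sigma_s^-M\in\cU\vee\cS_s$ form a torsion class
containing $\cS_s$. It also contains $\cU$, because for $M\in\cU$ the map
$\Sigma_s^-M\to M$ is surjective with kernel in $\cS_s$.
\end{proof}

\begin{lemma}\label{reduced}
Let $s_1\cdots s_{k+1}$ be a reduced word.
\begin{enumerate}
\item If $\cT$ contains none of $E_{s_1},\dots,E_{s_{k+1}}$, then
$E_{s_{k+1}}\notin s_k\cdots s_1\cT$.
\item $E_{s_{k+1}}\in s_k\cdots s_1\cM$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{sigma}(4), the modules
$L^\pm=\Sigma^\pm_{s_1}\cdots\Sigma^\pm_{s_k}E_{s_{k+1}}$ have dimension
$\beta_{k+1}+\sum_\nu c_\nu\beta_\nu$ with $c_\nu\ge0$. So they are non-zero.
Assume by induction that the lemma holds for the proper prefixes of the word.

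If (1) fails, then $L^-\in\cT$ by \eqref{action}. But $L^-$ is supported at the
$s_\nu$, so it has a non-zero quotient in some $\cS_{s_\nu}$, a contradiction.
If (2) fails, then $E_{s_{k+1}}\in(s_k\cdots s_1\cM)^\perp$. Then
$L^+\in\cM^\perp=0$ by \eqref{transport}, again a contradiction.
\end{proof}

\subsection{The braid relations}
Let $J=\{s,t\}$ with $m=m_{st}<\infty$, and let $s_1,s_2,\dots$ be one of the
two alternating sequences in $J$.

\begin{lemma}\label{braid}
Up to isomorphism, the functor $\Sigma^-_{s_m}\cdots\Sigma^-_{s_1}$ is the same
for both sequences.
\end{lemma}

\begin{proof}
We need two observations.

(a) \emph{If $\Ext^1(M,E_s\otimes Y)=0$ for all simple $Y$, then
$\Sigma_s^-M\to M$ is injective.} Otherwise there is a map
$h\colon\tilde M_s\to Y$, with $Y$ simple, which vanishes on
$\operatorname{im}\out_s$ but not on $\ker\inn_s$. Replace $M_s$, $\inn_s$,
$\out_s$ by $M_s\oplus Y$, $(\inn_s,h)$, $(\out_s,0)$. This is an extension of
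$M$ by $E_s\otimes Y$. It does not split, since $h$ does not factor through
$\inn_s$.

(b) \emph{If $\tp_sL=0$ and $\Ext^1(M,\Sigma_s^+L)=0$, then
$\Ext^1(\Sigma_s^-M,L)=0$.} An extension $0\to L\to M'\to\Sigma_s^-M\to0$ stays
exact under $\Sigma_s^+$. The unit $M\to\Sigma_s^+\Sigma_s^-M$ lifts to
$\Sigma_s^+M'$, and the adjoint of the lift is a splitting.

Now let $Q$ be projective and $Q_k=\Sigma^-_{s_k}\cdots\Sigma^-_{s_1}Q$. Fix
$k<m$ and a simple object $Y$. Put $L_k=E_{s_{k+1}}\otimes Y$ and
$L_{j-1}=\Sigma^+_{s_j}L_j$. By Lemma \ref{reduced}(1), the torsion class
$s_{j+1}\cdots s_{k+1}0$ does not contain $E_{s_j}$. By descending induction and
\eqref{transport}, it contains $L_j$. Hence $\tp_{s_j}L_j=0$ for $1\le j\le k$.
Starting from $\Ext^1(Q,L_0)=0$, (b) gives $\Ext^1(Q_k,L_k)=0$. By (a), the map
$Q_{k+1}\to Q_k$ is injective. Thus $Q_m$ is a submodule of $Q$, and $Q/Q_m$ has
a finite filtration whose subquotients are each supported at one vertex of $J$.

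The same vanishing of tops, for the word $s_2\cdots s_{m+1}$, shows that
$\Sigma^+_{s_2}\cdots\Sigma^+_{s_m}E_{s_{m+1}}$ has dimension
$s_2\cdots s_m\alpha_{s_{m+1}}=\alpha_{s_1}$. So it lies in $\cS_{s_1}$.
Therefore $\Sigma^+_{s_1}\cdots\Sigma^+_{s_m}$ kills both $\cS_s$ and $\cS_t$,
and by adjunction $\tp_sQ_m=\tp_tQ_m=0$.

If $Q'_m\subseteq Q$ comes from the other sequence, it follows that
$Q'_m\to Q/Q_m$ is zero. By symmetry $Q'_m=Q_m$. The two functors are right
exact and naturally isomorphic on projectives, so they are isomorphic.
\end{proof}

\begin{proposition}\label{orient}
Formula \eqref{action} defines an action of $W$ on torsion classes. For each
$\cT$ there is a unique orientation $\oo(\cT)$ such that, for all $x\in W$ and
$s\in S$,
\[x\alpha_s\in\oo(\cT)\iff E_s\notin x^{-1}\cT.\]
\end{proposition}

\begin{proof}
Keep $J$ and $m$ as above. We cannot have $E_{s_{k+1}}\in s_k\cdots s_1\cT$ for
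all $k=0,\dots,m$. Otherwise \eqref{action} would give a module
$\Sigma^+_{s_1}\cdots\Sigma^+_{s_m}E_{s_{m+1}}\in\cT$ of dimension
$s_1\cdots s_m\alpha_{s_{m+1}}$, which is a negative root. So the orbit of $\cT$
under $s$ and $t$ contains a class $\cT_0$ with $E_s,E_t\notin\cT_0$. By Lemma
\ref{reduced}(1),
\[s_m\cdots s_1\cT_0=\{M;\ \Sigma^-_{s_1}\cdots\Sigma^-_{s_m}M\in\cT_0\},\]
and by Lemma \ref{braid} this is the same for both sequences. Thus $(st)^m$
fixes $\cT_0$. It generates a normal subgroup of the free product
$\langle s\rangle*\langle t\rangle$, so it fixes the whole orbit. Hence $W$
acts. Lemma \ref{reduced}(1) also gives
\begin{equation}\label{ranktwo}
E_r\in y^{-1}\cT_0\iff y\alpha_r<0\qquad(y\in W_J,\ r\in J).
\end{equation}

Exactly one of $x^{-1}\cT$ and $sx^{-1}\cT$ contains $E_s$. So it remains to
show that if $w\alpha_s=\alpha_r$ with $r\in S$, then
$E_r\in\cT\iff E_s\in w^{-1}\cT$. We use induction on $\ell(w)$.

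If $w\ne1$, choose $t$ with $wt<w$. Then $t\ne s$. Write $w=w^Jw_J$ with
$J=\{s,t\}$ and $w^J$ minimal in $wW_J$. The roots $w^J\alpha_s$ and
$w^J\alpha_t$ are positive and $w\alpha_s$ is simple, so $w_J\alpha_s$ is a
simple root. Since $w_J\ne1$, this forces $m_{st}<\infty$. The claim holds for
$w_J$ by \eqref{ranktwo}, and for $w^J$ by induction. Hence it holds for $w$.
\end{proof}

We write $I(\cT)=\Phi^+\setminus\oo(\cT)$. By construction
\[I(w\cT)=w\cdot I(\cT),\qquad \alpha_s\in I(\cT)\iff E_s\in\cT.\]
Lemma \ref{reduced} gives $I(0)=\emptyset$ and $I(\cM)=\Phi^+$. Since
$\cS_s=s0$, we also have $I(\cS_s)=\{\alpha_s\}$.

\section{Biclosed sets}\label{biclosed}

\subsection{Reflection orders}
We write $\cT\lessdot\cT'$ if $\cT\subsetneq\cT'$ and no torsion class lies
strictly in between.

\begin{lemma}\label{cover}
Let $\cT\lessdot\cT'$ and $I(\cT)\ne I(\cT')$. Then there is a root $\beta$
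such that
\[I(\cT')=I(\cT)\sqcup\{\beta\}=s_\beta\cdot I(\cT),\]
and $\cT'$ contains a real brick of dimension $\beta$.
\end{lemma}

\begin{proof}
Put $\cW(\cT,\cT')=\cT'\cap\cT^\perp$. We first examine a single step.

Suppose that $E_s$ lies in neither class. Then $s\cT\lessdot s\cT'$. The modules
in $\cW(\cT,\cT')$ have $\tp_s=0$, and those in $\cW(s\cT,s\cT')$ have
$\soc_s=0$. By \eqref{transport}, $\Sigma_s^+$ is an equivalence between these
two categories, and it acts on dimensions by $s$. If $E_s$ lies in both classes,
the same holds with $\Sigma_s^-$.

Suppose instead that $E_s\in\cT'\setminus\cT$. Since $\cT\lessdot\cT'$, we have
\[\cT'=\cT\vee\cS_s,\qquad \cT=\{M\in\cT';\ \tp_sM=0\}.\]
By Lemma \ref{joinS}, $M\in\cT'$ implies $\Sigma_s^-M\in\cT$. The converse
follows from Lemma \ref{sigma}(2). Hence $\cT'=s\cT$. For
$M\in\cW(\cT,\cT')$ the map $\Sigma_s^-M\to M$ vanishes, so
$\cW(\cT,\cT')=\cS_s$.

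Now let $D$ be the set of walls on which $\oo(\cT)$ and $\oo(\cT')$ differ.
Take any gallery from $1$ which crosses a wall in $D$, and let the first such
crossing go from $x$ to $xs$. Applying the above along the gallery, we get
\[x^{-1}\cT\lessdot x^{-1}\cT'=sx^{-1}\cT,\qquad E_s\notin x^{-1}\cT.\]
We also get an equivalence $\cS_s\to\cW(\cT,\cT')$ which acts on dimensions by
$x$ and takes $E_s$ to a real brick. So $\beta=x\alpha_s$ is a positive root
which is determined by $\cW(\cT,\cT')$ and hence independent of the gallery.
Moreover $\beta\in I(\cT')\setminus I(\cT)$ and $\cT'=s_\beta\cT$.

In particular $D$ is stable under $s_\beta$. If $D$ contained a second wall,
then this wall or its image under $s_\beta$ would separate two adjacent chambers
on the same side of $\beta$ as $1$. Take a minimal gallery from $1$ to one of
them, followed by the step to the other. It crosses a wall in $D$ without
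crossing $\beta$, a contradiction.
\end{proof}

\begin{proposition}\label{chain}
Let $\mathcal K$ be a maximal chain of torsion classes. The map $I$ is order
preserving on $\mathcal K$, and there is a reflection order $\prec$ having all
$I(\cT)$, $\cT\in\mathcal K$, as initial sections. For all $\beta\in\Phi^+$ it
satisfies
\begin{equation}\label{flip}
s_\beta\cdot\{\gamma;\ \gamma\prec\beta\}=\{\gamma;\ \gamma\preceq\beta\}.
\end{equation}
\end{proposition}

\begin{proof}
By maximality, $\mathcal K$ contains $0$ and $\cM$ and is stable under unions
and intersections.

Let $\cT$ be the union or the intersection of a non-empty chain $(\cT_i)$. From
some member on, $E_s\in\cT_i$ if and only if $E_s\in\cT$. By \eqref{action},
$s\cT$ is then the union or the intersection of the corresponding $s\cT_i$.
Repeating this along a word, we see that for each $\beta$, from some member on,
$\beta\in I(\cT_i)$ if and only if $\beta\in I(\cT)$.

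Suppose that $\cT\subset\cT'$ in $\mathcal K$ disagree at $\beta$. Let $\cU$ be
the union of the members of $\mathcal K$ between them which agree with $\cT$ at
$\beta$. Let $\cU'$ be the intersection of the members with
$\cU\subsetneq\cdot\subseteq\cT'$. By the previous paragraph, at $\beta$ the
class $\cU$ agrees with $\cT$ and $\cU'$ agrees with $\cT'$. Hence
$\cU\lessdot\cU'$, and Lemma \ref{cover} gives
$\beta\in I(\cT')\setminus I(\cT)$.

So $I$ is order preserving on $\mathcal K$. Each positive root enters at exactly
one cover in $\mathcal K$, and distinct roots enter at distinct covers. This
defines a total order $\prec$ with the required initial sections, and
\eqref{flip} holds by Lemma \ref{cover}.

By \eqref{flip}, $s_\beta$ permutes the set
$\{\gamma;\ \gamma\succ\beta\}\cup\{-\gamma;\ \gamma\prec\beta\}$. Consider a
plane spanned by two roots, and apply \eqref{rho}. If $\rho_{i-1}$, $\rho_i$,
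$\rho_{i+1}$ are positive, then exactly one of $\rho_{i\pm1}$ precedes $\rho_i$.
Thus the positive roots $\rho_1,\rho_2,\dots$ form a monotone sequence, which
settles the finite case.

In the infinite case, for $j\le0<i$ we get
$-\rho_j\succ\rho_i\iff\rho_{2i-j}\succ\rho_i$. So the sequence
$\rho_1,\rho_2,\dots$ either increases and precedes all the $-\rho_j$, or
decreases and follows them all. The same holds with the two sequences exchanged.
Hence $\prec$ is the angular order or its reverse in every plane, and so it is a
reflection order.
\end{proof}

\begin{corollary}\label{bricks}
The map $I$ is order preserving. The set $I(\cT)$ is biclosed, and it is the
set of dimensions of the real bricks in $\cT$.
\end{corollary}

\begin{proof}
Every chain extends to a maximal one. So Proposition \ref{chain} and Lemma
\ref{cover} give everything except the inclusion $\dim N\in I(\cT)$ for a real
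brick $N\in\cT$.

We prove this by induction on the depth of $\beta=\dim N$. It is clear if
$\beta$ is simple. Otherwise choose $s$ with $(\beta,\alpha_s)>0$.

Suppose $E_s\in\cT$ and $\tp_sN=0$. Then $\Sigma_s^+N\in\cT$ by Lemma
\ref{sigma}(2). So $I(\cT)$ contains $s\beta$ and $\alpha_s$, hence also
$\beta$.

In the other cases, either $E_s\notin\cT$, or $E_s\in\cT$ and $\soc_sN=0$ by
Lemma \ref{brick}. By \eqref{transport}, $\Sigma_s^+N$, respectively
$\Sigma_s^-N$, is a real brick in $s\cT$ of dimension $s\beta$. Therefore
$s\beta\in s\cdot I(\cT)$, that is, $\beta\in I(\cT)$.
\end{proof}

\subsection{Joins}
We call a root $\beta$ \emph{forced} in a set $A\subseteq\Phi^+$ if it is a
positive linear combination of two roots in $A$, both of depth smaller than
$\dpt\beta$.

\begin{lemma}\label{inherit}
Let $A$ be biclosed, let $\beta\in A$ be non-simple, and suppose
$(\beta,\alpha_s)>0$. If $s\beta$ is forced in $s\cdot A$, then $\beta$ is
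forced in $A$.
\end{lemma}

\begin{proof}
Write $s\beta=a\gamma_1+b\gamma_2$ with $a,b>0$, $\gamma_i\in s\cdot A$ and
$\dpt\gamma_i\le\dpt\beta-2$. If neither $\gamma_i$ is $\alpha_s$, then
$s\gamma_1$ and $s\gamma_2$ force $\beta$.

Suppose $\gamma_1=\alpha_s$, so that $\alpha_s\notin A$. We have
$\beta=s\beta+c\alpha_s$ with $c>0$, and the complement of $A$ is closed. Hence
$s\beta\in A$. Also $\beta=-a\alpha_s+b\,s\gamma_2$. Eliminating $\alpha_s$ gives
\[(a+c)\beta=a\,s\beta+bc\,s\gamma_2,\]
so $s\beta$ and $s\gamma_2$ force $\beta$.
\end{proof}

\begin{proposition}\label{forced}
Let $\cU\subseteq\cT$ be torsion classes. If a real brick $N\in\cT$ lies neither
in $\cU$ nor in $\cU^\perp$, then $\dim N$ is forced in $I(\cT)$.
\end{proposition}

\begin{proof}
We use induction on the depth of $\beta=\dim N$, which lies in $I(\cT)$ by
Corollary \ref{bricks}. Each $\cS_s$ is contained in $\cU$ or in $\cU^\perp$, so
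$\beta$ is not simple. Choose $s$ with $(\beta,\alpha_s)>0$. There are four
cases.

\emph{Case 1: $\tp_sN=0$ and $E_s\in\cT$.} The real brick $\Sigma_s^+N$ lies in
$\cT$ by Lemma \ref{sigma}(2). So $s\beta$ and $\alpha_s$ lie in $I(\cT)$, and
they force $\beta$.

\emph{Case 2: $\tp_sN=0$ and $E_s\notin\cT$.} Then $E_s\notin\cU$. By
\eqref{transport}, the classes $s\cU\subseteq s\cT$ and the real brick
$\Sigma_s^+N$ satisfy the hypotheses. By induction $s\beta$ is forced in
$s\cdot I(\cT)$, and Lemma \ref{inherit} applies.

In the remaining cases $\tp_sN\ne0$. Then $E_s\in\cT$, and $\soc_sN=0$ by Lemma
\ref{brick}. So $\Sigma_s^-N$ is a real brick of dimension $s\beta$. Put
$\cU'=\cU\vee\cS_s\subseteq\cT$, and note that $N\notin\cU'^\perp$.

\emph{Case 3: $N\in\cU'$.} Then $\cU'\ne\cU$, so $E_s\notin\cU$. Lemma
\ref{joinS} gives $\Sigma_s^-N\in\cU'\subseteq\cT$. As in Case 1, $s\beta$ and
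$\alpha_s$ force $\beta$.

\emph{Case 4: $N\notin\cU'$.} Both $\cU'$ and $\cT$ contain $E_s$. Apply
\eqref{transport} to $s\cU'$ and $s\cT$. It shows that $s\cU'\subseteq s\cT$ and
$\Sigma_s^-N$ satisfy the hypotheses, and we conclude as in Case 2.
\end{proof}

\begin{corollary}\label{join}
$I(\bigvee_i\cT_i)$ is the smallest closed set containing all the $I(\cT_i)$.
\end{corollary}

\begin{proof}
Put $\cT=\bigvee\cT_i$. By Corollary \ref{bricks}, $I(\cT)$ is closed and
contains each $I(\cT_i)$. Let $A$ be another such set, and suppose that
$\beta\in I(\cT)\setminus A$ has minimal depth. Choose a real brick $N\in\cT$ of
dimension $\beta$. It lies in no $\cT_i$, since $\beta\notin A$. It has a
non-zero submodule in some $\cT_i$, so it does not lie in $\cT_i^\perp$. By
Proposition \ref{forced}, $\beta$ is forced in $I(\cT)$. The two forcing roots
lie in $A$ by minimality, so $\beta\in A$, a contradiction.
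\end{proof}

\subsection{Proof of Theorem \ref{dyer}}\label{proofdyer}
For a biclosed set $A$, let $\cT_A$ be the join of all torsion classes $\cT$
with $I(\cT)\subseteq A$. By Corollary \ref{join}, $I(\cT_A)\subseteq A$.

\begin{proposition}\label{realize}
We have $I(\cT_A)=A$.
\end{proposition}

\begin{proof}
Since $I(\cS_s)=\{\alpha_s\}$, the sets $I(\cT_A)\subseteq A$ contain the same
simple roots. Therefore the inclusion is preserved by each $s\in S$:
\[I(s\cT_A)=s\cdot I(\cT_A)\subseteq s\cdot A.\]
Hence $s\cT_A\subseteq\cT_{s\cdot A}$. Each of these two classes contains $E_s$
exactly when $\alpha_s\notin A$, so we may apply $s$ and get
$\cT_A\subseteq s\cT_{s\cdot A}$. The first inclusion, with $s\cdot A$ in place
of $A$, is the reverse of this. Thus $x\cT_A=\cT_{x\cdot A}$ for all $x\in W$,
and
\[x\alpha_s\in\oo(\cT_A)\iff E_s\notin\cT_{x^{-1}\cdot A}\iff
\alpha_s\notin x^{-1}\cdot A\iff x\alpha_s\in\oo_A.\qedhere\]
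\end{proof}

The map $A\mapsto\cT_A$ is order preserving, so it takes a chain of biclosed
sets to a chain of torsion classes. Extend the latter to a maximal chain.
Propositions \ref{chain} and \ref{realize} then give part (1) of Theorem
\ref{dyer}, with a reflection order satisfying \eqref{flip}.

By Corollary \ref{join} and Proposition \ref{realize}, the smallest closed set
containing biclosed sets $A_i$ is $I(\bigvee\cT_{A_i})$. It is biclosed by
Corollary \ref{bricks}. This proves part (2). \qed

\section{The positivity result}\label{positivity}

\subsection{Perversity}\label{perversity}
We use Soergel bimodules over the real polynomial ring $R$ of \cite{EW}, and
their bounded homotopy category $K$. Its Grothendieck ring is the Hecke algebra.
The shift $(1)$ acts by $q^{-1/2}$, and $[B_z]=C'_z$ by \cite{EW}. The complexes
\[F_s=[B_s\to R(1)],\qquad F_s^{-1}=[R(-1)\to B_s],\]
with $B_s$ in degree $0$, have classes $\tT_s^{\pm1}$. They are mutually inverse
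and satisfy the braid relations \cite{Ro}. So Lemma \ref{indep} shows that
$F_A(w)$ and $\Psi_A(w)$ are well defined.

Let $K^{\le0}$, respectively $K^{\ge0}$, consist of the objects isomorphic to a
complex whose term in degree $i$ is a sum of bimodules $B_z(j)$ with $j\ge i$,
respectively $j\le i$. Both classes are stable under extensions. The minimal
complex of an object is a summand of every complex representing it, so
$K^{\le0}\cap K^{\ge0}$ consists of the perverse complexes.

We use the following result of Elias and Williamson \cite[Theorem 6.9]{EW},
together with its dual (see \cite{Go}): for a reduced word, the complexes
$F_{s_1}\cdots F_{s_n}$ and $F_{s_1}^{-1}\cdots F_{s_n}^{-1}$ are perverse.

\begin{proof}[Proof of Theorem \ref{main}, parts (1) and (3)]
We use induction on $\ell(w)$, for all biclosed sets at once. By section
\ref{proofdyer}, $A$ is an initial section of a reflection order $\prec$
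satisfying \eqref{flip}. Take a reduced word $w=s_1\cdots s_n$, and list its
roots $\beta_\nu$ as $\gamma_1\prec\dots\prec\gamma_n$. Let $F^{(k)}$ be the
product of the $F_{s_\nu}^{\pm1}$ with exponent $-1$ exactly at the positions of
$\gamma_1,\dots,\gamma_k$. Then $F_A(w)$ is one of the $F^{(k)}$, and $F^{(0)}$
and $F^{(n)}$ are perverse.

Fix $k\ge1$, and let $\gamma_k=\beta_\nu$ and $t=s_{\gamma_k}$. Write
\[F^{(k-1)}=F'F_{s_\nu}F'',\qquad F^{(k)}=F'F_{s_\nu}^{-1}F''.\]
The identity of $B_s$ defines a chain map $F_s\to F_s^{-1}$. After cancelling
the two copies of $B_s$, its cone is a complex $[R(-1)\to R(1)]$ in degrees $-1$
and $0$. With $G=F'F''$ we get a distinguished triangle
\begin{equation}\label{triangle}
F^{(k-1)}\longrightarrow F^{(k)}\longrightarrow
Z_k\longrightarrow F^{(k-1)}[1],\qquad
Z_k=\operatorname{Cone}\bigl(G(-1)\to G(1)\bigr).
\end{equation}

We claim that $G\cong F_{A'}(tw)$, where $A'=\{\gamma;\ \gamma\prec\gamma_k\}$.
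Deleting $s_\nu$ gives a word for $tw$, possibly not reduced. Its roots are the
$\beta_\mu$ for $\mu<\nu$ and the $t\beta_\mu$ for $\mu>\nu$. By \eqref{flip},
for $\mu\ne\nu$ we have
\[t\beta_\mu\in\oo_{A'}\iff\beta_\mu\in\oo_{A'\cup\{\gamma_k\}}\iff
\beta_\mu\in\oo_{A'}.\]
So the signs which $A'$ assigns to this word are those occurring in $F'F''$.
The claim follows from Lemma \ref{indep}.

Since $\ell(tw)<\ell(w)$, the complex $G$ is perverse. Now $Z_k$ is an extension
of $G(-1)[1]$ by $G(1)$. Hence $Z_k\in K^{\le0}$ and $Z_k[-1]\in K^{\ge0}$. By
\eqref{triangle}, ascending induction from $F^{(0)}$ puts every $F^{(k)}$ in
$K^{\le0}$. Descending induction from $F^{(n)}$ puts every $F^{(k)}$ in
$K^{\ge0}$. This proves (1).

Taking classes in \eqref{triangle} gives
$[F^{(k)}]=[F^{(k-1)}]+\xi\,\Psi_{A'}(tw)$, and $[F^{(0)}]=\tT_w$. This proves
(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part (2)]
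By (1),
\[\Psi_A(w)=\sum_{z,i}(-1)^im_{z,i}\,q^{-i/2}C'_z.\]
The automorphism $q^{1/2}\mapsto-q^{1/2}$, $\tT_s\mapsto-\tT_s$ multiplies
$\Psi_A(w)$ by $(-1)^{\ell(w)}$ and $C'_z$ by $(-1)^{\ell(z)}$. So $m_{z,i}=0$
unless $i\equiv\ell(w)-\ell(z)\pmod2$. Now apply the automorphism
$q^{1/2}\mapsto q^{-1/2}$, $\tT_s\mapsto-\tT_s$. It multiplies $\Psi_A(w)$ by
$(-1)^{\ell(w)}$ and sends $C'_z$ to $(-1)^{\ell(z)}C_z$ \cite{KL}. The signs
cancel, and we obtain (2).
\end{proof}

A gallery starting at $x$ has the same signs for $A$ as its translate starting
at $1$ has for $x^{-1}\cdot A$. So the theorem holds for arbitrary starting
chambers as well.

\subsection{The converse}
\begin{proof}[End of the proof of Theorem \ref{main}]
Suppose that $A$ is not biclosed. Choose a plane $P$ such that $\oo_A\cap P$ is
not closed, with $m$ and $\rho_i$ as in \eqref{rho}. Put $e_i=1$ if
$\rho_i\in\oo_A$, and $e_i=-1$ otherwise.

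If $m=\infty$, the sequence $(e_i)$ changes sign at least twice. If $m<\infty$,
it changes sign more than twice in a period $2m$, and hence at least six times,
because $e_{i+m}=-e_i$. In both cases it contains a block
$\pm(1,-1,\dots,-1,1)$ of some length $k$ with $3\le k\le m$.

The walls of $P$ divide the chambers into regions. Join the two regions at the
ends of the block by a minimal gallery. Reversing the gallery if necessary, and
translating its start to $1$, we reach the following situation. We have a
reduced word $w=s_1\cdots s_n$ whose roots in $P$ are $\rho_1,\dots,\rho_k$, in
this order, with signs $1,-1,\dots,-1,1$.

Expand the product along this word from left to right, using
\[\tT_u\tT_s^{\varepsilon}=\begin{cases}
\tT_{us}&\text{if }\varepsilon u\alpha_s>0,\\
\tT_{us}-\varepsilon\xi\,\tT_u&\text{otherwise.}\end{cases}\]
The terms of degree two in $\xi$ correspond to the pairs $\nu<\mu$ with
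$\varepsilon_\nu=-1$ and $\varepsilon_\mu s_{\beta_\nu}\beta_\mu<0$. Such a pair
contributes $-\varepsilon_\mu\xi^2\,\tT_{s_{\beta_\nu}s_{\beta_\mu}w}$.

Take $z=s_{\rho_{k-1}}s_{\rho_k}w$. If
$s_{\beta_\nu}s_{\beta_\mu}=s_{\rho_{k-1}}s_{\rho_k}$, then these four
reflections generate a dihedral group \cite[Lemma 3.1]{Dbr}. So $\beta_\nu$ and
$\beta_\mu$ lie in $P$, and $(\beta_\nu,\beta_\mu)=(\rho_i,\rho_{i+1})$ for some
$i$. The condition $\varepsilon_\nu=-1$ gives $i\ge2$. Then
$s_{\rho_i}\rho_{i+1}=-\rho_{i-1}<0$, so we need $\varepsilon_\mu=1$, that is,
$i=k-1$. Thus $\xi^2\tT_z$ has coefficient $-1$, and (3) fails.
\end{proof}

\begin{remark}
The converse uses property (3). We have not shown that (1) or (2) alone implies
that $A$ is biclosed.
\end{remark}

\subsection{The case of unequal parameters}
Parts (1) and (2) of Theorem \ref{main} concern equal parameters. Lemma
\ref{indep} holds in the Artin group, so $\Psi_A(w)$ is well defined for any
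parameter system. The recursion used for (3) needs only this and the identity
$\tT_s^{-1}=\tT_s+\xi_s$, where $\xi_s=q_s^{-1/2}-q_s^{1/2}$. So for every
biclosed $A$, the coefficients of $\Psi_A(w)$ in the standard basis are
polynomials in the $\xi_s$ with non-negative integer coefficients.

\end{document}
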